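\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\tH}{\widetilde{\mathsf{H}}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Conductance of the rotor chain]{Asymptotic localization at infinite time for the rotor chain between heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weakly coupled anharmonic chains are expected to conduct heat more poorly than any power of the coupling $\eps$. For the rotor chain, this has been established up to times polynomial in $1/\eps$, or after adding noise at every site. We prove it for the conductance of the deterministic rotor chain between two Langevin heat baths, with the limit of infinite time taken first. For every $n$, the Green--Kubo conductance is $O(\eps^n)$, uniformly over all chains longer than some $N_n$. At fixed coupling, it is $O(T^{-n})$ in the temperature $T$.

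The proof constructs a corrected energy for the left part of the chain, whose failure to be conserved can be moved to the thermostatted rotor by commutators and dissipated there.
\end{abstract}

\maketitle

\section{Introduction}
How well a Hamiltonian lattice conducts heat is one of the basic questions of nonequilibrium statistical mechanics. In the standard setting, the two ends of a chain are connected to stochastic heat baths, while all interior particles follow Newton's equations \cite{BLR}. The harmonic chain can be solved explicitly \cite{RLL}. For a class of anharmonic chains, a steady state is known to exist and to carry heat from the hot end to the cold end \cite{EPR1,EPR2}. Very little is known about the size of this current.

The \emph{rotor chain} is a standard test case, because simulations indicate that it obeys Fourier's law \cite{GS,GLPV}. It becomes a very poor conductor at high temperature or, equivalently, at weak coupling. The rate at which this happens has been debated. Early data were fitted to exponential laws. Later simulations with Langevin baths gave the power $T^{-3.2}$ \cite{LLL}, and the law $T^{-3.64}$ was proposed in \cite{LLTLT} for the conductance as $T\to\infty$, with an exponent independent of the length.

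De Roeck and Huveneers \cite{DH} argued that transport should instead be smaller than \emph{every} power of the coupling $\eps$, a phenomenon known as \emph{asymptotic localization}. See \cite{Basko,Huv} for disordered chains and \cite{DH2} for a review. The reason is that neighboring rotors typically turn at very different speeds, and resonances are too sparse to carry energy over long distances. They proved that the Green--Kubo integral of the isolated chain is smaller than any power of $\eps$ when it is cut off at a time equal to a large power of $1/\eps$. They also proved such a bound without the cutoff, when every velocity is flipped at random at a rate equal to a large power of $\eps$. Weak coupling expansions in the presence of bulk noise are studied in \cite{BHLLO}. As stressed in \cite{DH}, what is missing for the deterministic dynamics is the exchange of the limits $t\to\infty$ and $\eps\to0$.

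In this paper we prove asymptotic localization for the conductance of the chain between heat baths. There is no noise in the bulk, the limit $t\to\infty$ comes first, and the bound is uniform in the length.

\subsection{Description of the model}
Consider $N$ rotors with angles $q_i\in\R/2\pi\Z$ and momenta $p_i\in\R$. The \emph{bond} $b$ joins the sites $b$ and $b+1$, and $r_b=q_{b+1}-q_b$. The Hamiltonian is
$$
H=\frac12\sum_{i=1}^Np_i^2-\eps\sum_{b=1}^{N-1}\cos r_b .
$$
The end rotors are connected to baths with friction $\gamma>0$ and temperatures $T_1,T_N>0$:
\begin{equation}\label{sde}
\begin{split}
\mathrm{d}r_b&=(p_{b+1}-p_b)\dd t,\\
\mathrm{d}p_i&=\eps(\sin r_i-\sin r_{i-1})\dd t+\mathbf 1_{\{i=1,N\}}\big(-\gamma p_i\dd t+\sqrt{2\gamma T_i}\dd B^{(i)}_t\big).
\end{split}
\end{equation}
Here $\sin r_0=\sin r_N=0$, and $B^{(1)},B^{(N)}$ are independent Wiener processes. The energy current from the first rotor into the chain, and its time integral, are
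$$
J=-\eps p_1\sin r_1,\qquad Q_t=\int_0^tJ(X_s)\dd s,
$$
where $X_t$ denotes the solution of \eqref{sde}.

When $T_1=T_N=T$, the Gibbs measure $\mu\propto e^{-H/T}\dd r\dd p$ is invariant. We write $\mathbb E$ for the expectation of the process started from $\mu$. The \emph{conductance} is defined by the Green--Kubo formula for open systems \cite{RT,KDN}, in the form
\begin{equation}\label{GK}
G_N(T,\eps,\gamma)=\limsup_{t\to\infty}\frac{\mathbb E[Q_t^2]}{2T^2t}.
\end{equation}
The choice of bond does not matter. Indeed, the integrated currents across two bonds differ by the change of the energy stored between them, which is bounded in mean square.

\subsection{Statement of the result}
Our main result says that a layer of $N_n$ rotors insulates to order $n$, at all times.

\medskip
\noindent{\bf Theorem 1.}
{\it For every integer $n\ge1$ there are constants $N_n,C_n<\infty$ such that the following holds for all $N\ge N_n$ and all $\gamma>0$.
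\begin{itemize}
\item If $T=1$ and $0<\eps\le1$, then
$$
\mathbb E[Q_t^2]\le C_n\big(1+(\gamma+\gamma^{-1})\,\eps^n\,t\big)\qquad\text{for all }t\ge0 .
$$
In particular, $G_N(1,\eps,\gamma)\le C_n(\gamma+\gamma^{-1})\,\eps^n$.
\item If $\eps=1$ and $T\ge1$, then $G_N(T,1,\gamma)\le C_n(\gamma+\gamma^{-1})\,T^{-n}$.
\end{itemize}}

\medskip
The same bound holds directly for the response of the steady current to a small temperature difference. This does not rely on the validity of the Green--Kubo formula.

\medskip
\noindent{\bf Theorem 2.}
{\it Let $N\ge N_n$, $0<\eps\le1$ and $\gamma>0$. For $T$ in a sequence tending to $1$, let $\nu_T$ be an invariant probability measure of \eqref{sde} with $T_1=1$ and $T_N=T\neq1$. If $\nu_T$ converges weakly to the Gibbs measure at temperature $1$, then
$$
\limsup_{T\to1}\frac{|\nu_T(J)|}{|T-1|}\le C_n(\gamma+\gamma^{-1})\,\eps^n .
$$}

\subsection{Remarks on the result}
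\begin{itemize}
\item The only earlier bound on $G_N$ that we know of is the elementary $O(\eps^2)$, see \eqref{trivial}. Theorem 1 also shows that no power law with an exponent independent of $N$ describes $G_N$ as $T\to\infty$. Our $N_n$ is doubly exponential in $n$, so the theorem says nothing about the lengths simulated in \cite{LLL,LLTLT}.

\item The conjecture of \cite{DH} concerns the bulk conductivity, for which the length tends to infinity first. Its counterpart here would be a bound on $NG_N$ that is uniform in $N$. We do not prove such a bound, and that conjecture remains open. What we settle is the corresponding question for the conductance.

\item Theorem 1 is unconditional. In Theorem 2 the steady states are part of the hypothesis. Their existence was proved for three and four rotors in \cite{CEP,CE}.

\item Three ingredients are adapted from \cite{DH}: a normal form with smooth cutoffs, cutoff functions that are constant in resonant directions, and the idea of cutting the chain at a place that depends on the momenta. The underlying geometry goes back to Nekhoroshev \cite{Nek}. Moving the effect of a bath along a chain by commutators is H\"ormander's method \cite{Hor}, as used in \cite{EPR1}. Upper bounds through test functions are familiar for chains with bulk noise \cite{BO}. The new step is to make the normal form gain more than the commutators lose, uniformly in $N$. We prove everything that we need from these constructions.
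\end{itemize}

\subsection{Future perspectives}
\begin{itemize}
\item It would be interesting to bound the steady current for a fixed temperature difference. One would have to show that the steady state does not concentrate on resonant configurations.
\item Our proof uses the invariance of $H$ under a common rotation of all angles, through Lemma \ref{average}. It does not cover the on-site potentials allowed in \cite{DH}.
\end{itemize}

\subsection{Organization of the paper}
Section 2 gives a criterion for an observable to have small fluctuations over arbitrarily long times. Section 3 explains the strategy. In Section 4 we build an energy that is insensitive to short resonances, and in Section 5 we correct it and estimate its time derivative. Theorem 1 is proved in Section 6, which is followed by a brief discussion. Theorem 2 is proved in the appendix.

\section{Probability preliminary}
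From now on $T=1$ unless stated otherwise. Under $\mu$ all the variables $p_i,r_i$ are independent. Each $p_i$ is a standard Gaussian, and each $r_i$ has density proportional to $e^{\eps\cos r_i}$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and $\partial_i=\partial_{p_i}$. The adjoints in $L^2(\mu)$ are
$$
\partial_i^*=-\partial_i+p_i,\qquad\partial_{r_i}^*=-\partial_{r_i}+\eps\sin r_i .
$$
The generator of \eqref{sde} is $A-\gamma D$, where $D=\partial_1^*\partial_1+\partial_N^*\partial_N$ and
$$
A=\sum_b(p_{b+1}-p_b)\partial_{r_b}+\eps\sum_i(\sin r_i-\sin r_{i-1})\partial_i=-A^* .
$$

\medskip
{\bf A. Local functions.}
A \emph{local function} is a smooth function of $(p_i,r_i)_{i\le i_0}$ whose derivatives all have polynomial growth. It may depend on $\eps$, but $i_0$ may not. The action of $A$ on such a function is the same for all large $N$, so $N$ plays no role until Section 6. We denote by $\Pi_b$ the integration of $(p_i,r_i)_{i\le b}$ with respect to $\mu$, and $\Pi_0$ is the identity. Set
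$$
w=\eps^{1/20},\qquad\eta=\eps/w^2=\eps^{9/10}.
$$
The number $w$ will be the width of the resonances. For a derivative $\partial^\alpha$ in $(p,r)$, let $|\alpha|_p$ be its order in $p$. Given $\rho=\rho(\eps)>0$, we define two classes of local functions:
\begin{align*}
g\in\cS(\rho)&\quad\text{if}\quad|\partial^\alpha g|\le C_\alpha\,\rho\,w^{-|\alpha|_p}(1+|p|)^{C_\alpha}\ \text{ for all }\alpha,\\
g\in\cO(\rho)&\quad\text{if}\quad\|(1+|p|)^s\partial^\alpha g\|\le C_{\alpha,s}\,\rho\,w^{-|\alpha|_p}\ \text{ for all }\alpha,s .
\end{align*}
Here $p=(p_i)_{i\le i_0}$, and the constants are uniform for small $\eps$. We call $g\in\cS(\rho)$ \emph{bounded} if the factor $(1+|p|)^{C_\alpha}$ can be omitted.

We have $\cS(\rho)\cS(\rho')\subset\cS(\rho\rho')$ and $\cS(\rho)\subset\cO(\rho)$. Both classes are preserved by $\Pi_b$, by $\partial_{r_i}^*$, and by multiplication by $p_i$, $\sin r_i$ or $\cos r_i$. The operators $\partial_i$ and $\partial_i^*$ replace $\rho$ by $\rho/w$. Since $\eps\le w$, both classes are preserved by $A$. For any set $\Omega$, the Cauchy--Schwarz inequality gives
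\begin{equation}\label{rare}
\|\mathbf 1_\Omega(1+|p|)^s\|\le C_s\,\mu(\Omega)^{1/4}.
\end{equation}

\medskip
{\bf B. Variance of time integrals.}
The next lemma is a standard use of forward and backward martingales \cite{LZ}.

\begin{lem}\label{variance}
Let $F,f$ be local functions that do not depend on $p_N$. For all $t\ge0$,
$$
\mathbb E\Big[\Big|\int_0^t(AF+\partial_1^*f)(X_s)\dd s\Big|^2\Big]^{1/2}\le2\|F\|+\sqrt{2\gamma t}\,\|\partial_1F\|+\sqrt{2t/\gamma}\,\|f\| .
$$
\end{lem}
\begin{proof}
The reversed process $(X_{t-s})_{0\le s\le t}$ is a stationary diffusion with generator $-A-\gamma D$. Let $g$ be a local function independent of $p_N$. It\^o's formula in the two directions of time gives
\begin{align*}
g(X_t)-g(X_0)&=\int_0^t(Ag-\gamma Dg)(X_s)\dd s+M^g,\\
g(X_0)-g(X_t)&=\int_0^t(-Ag-\gamma Dg)(X_s)\dd s+\hat M^g,
\end{align*}
where $M^g$ and $\hat M^g$ both have second moment $2\gamma t\|\partial_1g\|^2$. Subtracting the two lines with $g=F$ bounds the integral of $AF$. Adding them with $g=\int_0^{p_1}f\dd p_1$, for which $Dg=\partial_1^*f$, bounds the integral of $\partial_1^*f$.
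\end{proof}

For example, the identity
\begin{equation}\label{trivial}
J=\partial_1^*(-\eps\sin r_1)
\end{equation}
gives $G_N\le\eps^2/\gamma$. In view of the lemma, we define
$$
\cN(\rho)=\{AF+\partial_1^*f:\ F,f\in\cO(\rho)\}.
$$

\medskip
{\bf C. Hypoellipticity.}
A divergence in any variable can be moved to the first rotor, at the price of one factor $\eps^{-1}$ per site.

\begin{lem}\label{brackets}
If $g\in\cO(\rho)$, then $\partial_i^*g$ and $\partial_{r_i}^*g$ belong to $\cN(\rho\eps^{-i})$. If $i\le W$ and $g$ involves only indices up to $W$, the corresponding $F$ and $f$ involve only indices up to $W+2i$.
\end{lem}
\begin{proof}
With the convention $\partial_{r_0}=0$, we have
\begin{equation}\label{comm}
[\partial_i,A]=\partial_{r_{i-1}}-\partial_{r_i},\qquad[\partial_{r_i},A]=\eps\cos r_i\,(\partial_i-\partial_{i+1}).
\end{equation}
Taking adjoints, and using $[X,A]^*=X^*A-AX^*$, we obtain
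\begin{align}
\partial_{r_i}^*g&=\partial_{r_{i-1}}^*g-\partial_i^*Ag+A\partial_i^*g,\label{stepr}\\
\partial_{i+1}^*(g\cos r_i)&=\partial_i^*(g\cos r_i)-\eps^{-1}\big(\partial_{r_i}^*Ag-A\partial_{r_i}^*g\big).\label{stepp}
\end{align}
We argue by induction in the order $p_1,r_1,p_2,r_2,\dots$. The claim for $p_1$ is trivial. The claim for $r_i$ follows from \eqref{stepr}, because $A\partial_i^*g\in\cN(\rho/w)$.

For $p_{i+1}$ we must deal with the zeros of the cosine. One checks that $g=g_1\cos r_i+\partial_{r_i}^*g_2$, where
$$
g_1=g\cos r_i-\partial_{r_i}^*(g\sin r_i),\qquad g_2=g\sin r_i\cos r_i
$$
both belong to $\cO(\rho)$. Hence $\partial_{i+1}^*g=\partial_{i+1}^*(g_1\cos r_i)+\partial_{r_i}^*(\partial_{i+1}^*g_2)$. The first term lies in $\cN(\rho\eps^{-i-1})$ by \eqref{stepp}, and the second in $\cN(\rho w^{-1}\eps^{-i})$. Each step applies $A$ once, which adds at most one index.
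\end{proof}

\medskip
{\bf D. A criterion for small fluctuations.}

\begin{lem}\label{criterion}
Let $R$ be a local function of $(p_i,r_i)_{i\le W}$ with $\mu(R)=0$. Assume that $\Pi_bR\in\cO(\eps^{b+n+3})$ for $0\le b<W$. Then $R\in\cN(\eps^{n+1})$, with $F$ and $f$ involving only indices up to $3W$.
\end{lem}
\begin{proof}
We have $R=\sum_{b=1}^W(\Pi_{b-1}R-\Pi_bR)$. Fix $b$, let $u=\Pi_{b-1}R\in\cO(\eps^{b+n+2})$, and let $\bar u$ be the Gaussian average of $u$ in $p_b$. Let $P_t=e^{-t\partial_b^*\partial_b}$ be the Ornstein--Uhlenbeck semigroup in $p_b$. Since $\partial_bP_t=e^{-t}P_t\partial_b$,
$$
u-\bar u=\partial_b^*g_1,\qquad g_1=\int_0^\infty e^{-t}P_t\partial_bu\dd t .
$$
The operators $P_t$ are uniformly bounded on each polynomially weighted $L^2(\mu)$. This follows from Jensen's inequality, the symmetry of $P_t$, and the bound $P_t(1+|p|)^{2s}\le C_s(1+|p|)^{2s}$. Therefore $g_1\in\cO(\eps^{b+n+2}/w)$.

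Next, $\bar u-\Pi_bu$ has mean zero in $r_b$. It equals $\partial_{r_b}^*g_2$ for the periodic function
$$
g_2=-e^{-\eps\cos r_b}\int_0^{r_b}(\bar u-\Pi_bu)\,e^{\eps\cos r}\dd r\ \in\ \cO(\eps^{b+n+2}).
$$
By Lemma \ref{brackets}, $u-\Pi_bu=\partial_b^*g_1+\partial_{r_b}^*g_2$ belongs to $\cN(\eps^{n+1})$.
\end{proof}

\section{Proof strategy}

\subsection{Main idea: an energy whose defect the bath can absorb}
The current is $J=-A(p_1^2/2)$. For any local function $E$ we may therefore write
\begin{equation}\label{split}
J=A\big(E-\tfrac12p_1^2\big)-AE .
\end{equation}
By Lemma \ref{variance}, the first term contributes little to the conductance if $\partial_1E\approx p_1$. The second contributes little if it satisfies Lemma \ref{criterion}. One should think of $E$ as the energy to the left of a cut, corrected by terms that depend on the angles so that it is nearly conserved. Sections 4 and 5 are devoted to the following statement.

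\begin{thm}\label{energy}
For every $n\ge3$ there are an integer $W$ and a function $E\in\cS(1)$ of $p_1,\dots,p_W,r_1,\dots,r_{W-1}$ such that, for small $\eps$,
$$
\|\partial_1E-p_1\|\le C\eps^n,\qquad\Pi_b(AE)\in\cO(\eps^{b+n+3})\quad\text{for }0\le b<W .
$$
\end{thm}

\subsection{Mechanism of energy transfer}
This subsection is informal. Perturbation theory to order $d$ leaves an error of size slightly larger than $\eps^d$, spread over at least $d$ sites. Moving this error to the bath costs at least $\eps^{-d}$, so nothing is gained. This is why the decomposition of the current in \cite{DH} does not by itself bound $G_N$. We distinguish three ways in which energy can cross the cut.

\medskip
{\it Short resonances.} A resonance $k\cdot p\approx0$ is short if its order is at most a fixed multiple of $n$ plus its distance to the bath. We avoid these by moving the cut, according to a rule that short resonances cannot change. Short resonances can link the cut to the first rotor only if many of them occur at once, which is rare.

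\medskip
{\it Long resonances.} A single resonance of high order can link the cut to the first rotor, and this is not rare. We leave such terms in $AE$ and let the bath absorb them. A term in which a bond occurs exactly once oscillates in the angle of that bond, so it only has to be moved from there. A term that does not oscillate along a stretch of bonds must contain each of them at least twice. It then gains two powers of $\eps$ per site, while moving it costs one.

\medskip
{\it Sequences of resonances.} Overlapping short resonances can make the position of the cut depend on very distant momenta. The probability of this is small, but far too large to pay for the distance. We add a correction to $E$ that makes its average over the first $b$ rotors decay almost like $\eps^{2b}$ for large $b$. This step is responsible for the uniformity in $N$.

\section{Removal of short resonances}
Fix $n\ge3$. Define
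$$
\ell(u)=10(u+n),\qquad s_0=0,\qquad s_{j+1}=s_j+\ell(s_j),
$$
and
\begin{equation}\label{param}
m=240(n+1),\quad a=s_m,\quad\Lambda=m+2+320a,\quad W=s_\Lambda,\quad M=3W .
\end{equation}
Note that $s_{m+1}>3a$ and $0.6\,a\ge n+3$. In this section and the next we work with the first $W$ rotors, so $p\in\R^W$. Constants may depend on $n$, and $\eps$ is small depending on $n$.

\subsection{The normal form}
We use formal power series in the variables $z_b=\eps e^{\mathrm ir_b}$ and $\bar z_b=\eps e^{-\mathrm ir_b}$, $1\le b<W$, which are treated as independent. The coefficients are functions of $p$ and may depend on $\eps$. A \emph{term} $g(p)z^\alpha\bar z^\beta$ has \emph{degree} $|\alpha|+|\beta|$. It \emph{contains} the bond $b$ if $\alpha_b+\beta_b\ge1$. Its \emph{frequency} is
$$
k=\sum_b(\alpha_b-\beta_b)(e_{b+1}-e_b)\in\Z^W,
$$
and $\nabla_q$ acts on it as multiplication by $\mathrm ik$. The Poisson bracket is $\{f,g\}=\nabla_pf\cdot\nabla_qg-\nabla_qf\cdot\nabla_pg$. The Hamiltonian of the first $W$ rotors is
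$$
\sH=K+V,\qquad K=\tfrac12|p|^2,\qquad V=-\tfrac12\sum_b(z_b+\bar z_b).
$$
For a series $g$, let $[g]$ be the function obtained by keeping the terms of degree at most $M$ and substituting the values of $z_b,\bar z_b$.

Let $\cA_s$ be the set of series whose coefficients of degree $d$ lie in $\cS(w^{s-2d})$ for every $d$. Then $\{\cA_s,\cA_{s'}\}\subset\cA_{s+s'-1}$ and $V\in\cA_2$, and the operator $\{\sH,\cdot\}$ preserves $\cA_0$.

\begin{lem}\label{average}
Let $g\in\rho\cA_0$.
\begin{itemize}
\item[(a)] If all terms of $g$ have degree at least $d$, then $[g]\in\cS(\rho\eta^d)$.
\item[(b)] If all terms of $g$ contain every bond of a set $\mathcal B\subset\{1,\dots,b\}$, then $\Pi_b[g]\in\cS(\rho\eta^{2|\mathcal B|})$.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) is immediate. For (b), consider a term of degree $d$ in which exactly $d'$ bonds of $\mathcal B$ occur once. Then $d+d'\ge2|\mathcal B|$. The angles are independent and $\mu(e^{\pm\mathrm ir_c})=O(\eps)$ for each bond $c$. So the image of the term under $\Pi_b$ lies in $\cS(\rho\eta^d\eps^{d'})$, and $\eps\le\eta$.
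\end{proof}

A term is \emph{connected}, with \emph{sites} $[u,v]$, if $u<v$, the bonds it contains are exactly $u,\dots,v-1$, and its coefficient depends only on $p_u,\dots,p_v$. Its frequency is then supported in $[u,v]$, and $v-u$ is at most its degree. The bracket of two connected terms vanishes unless they share a site, and in that case it is connected.

\begin{lem}\label{normal}
There are series $\chi\in\cA_1$ and $Z\in\cA_2$, consisting of connected terms with bounded coefficients, such that
$$
\sH=U\tH,\qquad\text{where}\quad U=\exp\{\chi,\cdot\},\quad\tH=K+Z .
$$
The coefficient of a term of $Z$ with frequency $k$ is supported in $\{|k\cdot p|<w\}$.
\end{lem}
\begin{proof}
Write $\mathrm{ad}=\{\chi,\cdot\}$. The equation $K+Z=e^{-\mathrm{ad}}\sH$ reads
$$
Z=\{K,\chi\}+Y,\qquad Y=e^{-\mathrm{ad}}V+\sum_{j\ge2}\frac{(-\mathrm{ad})^{j-1}}{j!}\{K,\chi\}.
$$
The part of $Y$ of degree $d$ involves only terms of $\chi$ of degree less than $d$, so we can proceed by induction on $d$. Let $\zeta$ be smooth, supported in $(-1,1)$ and equal to $1$ near $0$. If a term of $Y$ has coefficient $y$ and frequency $k$, give the same monomial the coefficients
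$$
\zeta(k\cdot p/w)\,y\quad\text{in }Z,\qquad-\frac{1-\zeta(k\cdot p/w)}{\mathrm i\,k\cdot p}\,y\quad\text{in }\chi .
$$
The second coefficient is zero when $k=0$. The coefficient in $\{K,\chi\}$ is then $-(1-\zeta)y$, so the equation holds.

Suppose that $\chi\in\cA_1$ and $\{K,\chi\}\in\cA_2$ below degree $d$. Then $Y\in\cA_2$ in degree $d$, and the formulas give the same bounds for $\chi$, $\{K,\chi\}$ and $Z$ in degree $d$. Connectedness and boundedness are inherited in the same way.
\end{proof}

The map $U$ preserves products, brackets and the class $\cA_0$, and it does not lower degrees.

We write $\chi_{\le c}$, $\tH_{>c}$, $\tH_{(c,x]}$, and so on, for the sum of the connected terms and kinetic energies whose sites lie in the indicated range. Let $U_{\le c}$ and $U_{>c}$ be generated by $\chi_{\le c}$ and $\chi_{>c}$. Let $g|_c$ be obtained from $g$ by setting $z_c=\bar z_c=0$, with $g|_0=g|_W=g$. Setting variables $z_b,\bar z_b$ to zero respects brackets, and $\{\chi_{\le c},\chi_{>c}\}=0$. Hence $U_{\le c}$ and $U_{>c}$ commute, and
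\begin{equation}\label{factor}
(Ug)|_c=U_{\le c}U_{>c}(g|_c),\qquad U_{\le c}\tH_{\le c}=\sH_{\le c},\qquad U_{>c}\tH_{>c}=\sH_{>c}.
\end{equation}
On series that do not contain the bond $c$, the map $U_{\le c}$ acts only on the variables of index at most $c$, and $U_{>c}$ only on those of index greater than $c$.

\subsection{Flat cutoff functions}
Let $\cK$ be the finite set of nonzero $k\in\Z^W$ such that, with $u=\min\supp k$,
$$
|k|_1\le2\ell(u),\qquad\supp k\subset[u,u+\ell(u)].
$$
A connected term with sites $[u,v]$ is \emph{short} if its degree is at most $\ell(u)$. Since $\ell$ is increasing, the frequency of a short term is zero or belongs to $\cK$.

We say that $k\in\cK$ has \emph{level} $l$, and write $k\in\cK_l$, if $s_{l-1}<\min\supp k\le s_l$. Vectors of level less than $l$ are supported in $[1,s_l]$. Vectors of level greater than $l$ are supported in $(s_l,W]$.

A function $g(p)$ is \emph{flat} if, for every $k\in\cK$,
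\begin{equation}\label{flat}
k\cdot\nabla g=0\quad\text{on }\{|k\cdot p|<w\}.
\end{equation}
Flat functions form an algebra. By Lemma \ref{normal}, they Poisson commute with all short terms of $Z$.

\begin{lem}\label{cutoff}
There is a constant $C_*$ with the following property. Let
$$
\Omega_l=\{p:\ |k\cdot p|>C_*w\ \text{ for all }k\in\cK_l\}.
$$
For each $\cT\subset\cK$ there is a flat bounded function $\theta_\cT\in\cS(1)$, with values in $[0,1]$, such that:
\begin{itemize}
\item[(a)] $\theta_\cT(p)=0$ if $|k\cdot p|<w$ for some $k\in\cT$;
\item[(b)] $\theta_\cT(p)=1$ if $|k\cdot p|>C_*w$ for all $k\in\cT$;
\item[(c)] if all levels in $\cT$ exceed $l$, then $\partial_i\theta_\cT=0$ on $\Omega_l$ for $i\le s_l$;
\item[(d)] if all levels in $\cT$ are less than $l$, then $\partial_i\theta_\cT=0$ on $\Omega_l$ for $i>s_l$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\kappa=\max_{k\in\cK}|k|$. Two vectors are adjacent if their supports meet. The \emph{clusters} of a linearly independent set $I\subset\cK$ are its connected components for this relation. Let $\pi_I$ be the orthogonal projection onto $\spn I$. For $y\in\R^W$ and a large constant $B$, define
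$$
\sigma(I,y)=\sum_{I'\text{ cluster of }I}\big(B^{|I'|}-|\pi_{I'}y|^2\big),\qquad\sigma(\emptyset,y)=0 .
$$
Different clusters have disjoint supports, so the squared projections add up to $|\pi_Iy|^2$. Call $I$ \emph{optimal} at $y$ if it maximizes $\sigma(\cdot,y)$ among all linearly independent subsets of $\cK$.

\medskip
{\it Step 1: if $I$ is optimal at $y$ and $k\in\cK\cap\spn I$, then $|k\cdot y|\le\kappa B^{W/2}$.}
Each cluster satisfies $|\pi_{I'}y|^2\le B^{|I'|}$, since otherwise removing it would increase $\sigma$. For $B\ge2$ and integers $d_j\ge1$ we have $\sum B^{d_j}\le B^{\sum d_j}$. Thus $|\pi_Iy|^2\le B^W$.

\medskip
{\it Step 2: if $I$ is optimal at $y$, $k\in\cK$ and $|k\cdot y|\le1+\kappa$, then $k\in\spn I$.}
Suppose not. Let $I_0$ be the union of the clusters adjacent to $k$, and let $d=|I_0|$. Adding $k$ to $I$ creates the cluster $I_0\cup\{k\}$ and leaves the others unchanged. The vector $k'=k-\pi_{I_0}k$ is nonzero, and its length is bounded below because $\cK$ is finite. By Step 1, $|\pi_{I_0}y|^2\le B^d$. Therefore
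$$
|\pi_{I_0\cup\{k\}}y|^2-|\pi_{I_0}y|^2=\frac{(k\cdot y-k\cdot\pi_{I_0}y)^2}{|k'|^2}\le CB^d,
$$
with $C$ independent of $B$. So $\sigma$ increases by at least $B^{d+1}-B^d-CB^d$. We fix $B>C+2$ and obtain a contradiction.

\medskip
{\it Step 3: definition and flatness.}
Let $\mathcal G$ be the closed set of those $y$ at which some optimal $I$ satisfies $\cT\cap\spn I=\emptyset$. Let $\varphi$ be a smooth probability density supported in the unit ball, and set
$$
\theta_\cT(p)=(\mathbf 1_{\mathcal G}*\varphi)(p/w),\qquad C_*=\kappa B^{W/2}+\kappa .
$$
This is a bounded element of $\cS(1)$. Step 2 gives (a), and Step 1 gives (b).

Let $k\in\cK$, and let $y$ and $y'=y+tk$ both lie in the slab $\{|k\cdot y|\le1+\kappa\}$. At either point, only sets $I$ with $k\in\spn I$ can be optimal. For these sets,
$$
\sigma(I,y')-\sigma(I,y)=|y|^2-|y'|^2,
$$
which does not depend on $I$. Thus $y$ and $y'$ have the same optimal sets, and $\mathbf 1_{\mathcal G}(y)=\mathbf 1_{\mathcal G}(y')$. After convolution this gives \eqref{flat}.

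\medskip
{\it Step 4: locality.}
Let $p\in\Omega_l$ and $|y-p/w|\le1$. By Step 1, an optimal set at $y$ contains no vector of level $l$. It is therefore a union $I_-\cup I_+$, with levels less than $l$ in $I_-$ and greater than $l$ in $I_+$. The two parts are supported on opposite sides of the bond $s_l$, so they can be chosen independently, and $\sigma=\sigma(I_-,y)+\sigma(I_+,y)$. The optimal sets are thus exactly the unions of the maximizers of two separate problems. The first involves only $(y_i)_{i\le s_l}$, and the second only $(y_i)_{i>s_l}$. Whether $y\in\mathcal G$ is decided by the second problem in case (c), and by the first in case (d).
\end{proof}

The open set $\Omega_l$ depends only on $(p_i)_{i>s_{l-1}}$. Vectors of distinct levels have distinct first sites, so they are linearly independent. It follows that, for distinct levels $l_1,\dots,l_j$,
\begin{equation}\label{levels}
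\mu(\Omega_{l_1}^c\cap\dots\cap\Omega_{l_j}^c)\le Cw^j .
\end{equation}

\subsection{The energy to the left of a moving cut}
For $1\le j\le m$, put
$$
\theta_j=\theta_{\cK_j\cup\cK_{j+1}},\qquad\vartheta_j=\theta_j\prod_{j<j'\le m}(1-\theta_{j'}),\qquad\Phi_0=\sum_{j=1}^m\vartheta_j\,\tH_{\le s_j}\in\cA_0 .
$$
Thus we cut the chain at the farthest of the bonds $s_1,\dots,s_m$ that has no short resonance nearby. The next lemma says that only long resonances change $\Phi_0$. We need it for each part of the chain to the right of a missing bond.

\begin{lem}\label{defect}
Let $\Phi=\Phi_0+g$, where $g(p)$ is flat, and let $0\le c<W$. Then all terms of $\{\tH_{>c},\Phi|_c\}$ have degree greater than $\ell(c)$.
\end{lem}
\begin{proof}
Every term of $Z_{>c}$ of degree at most $\ell(c)$ is short. These terms, and $K_{>c}$, commute with the flat functions $g$ and $\vartheta_j$. It remains to consider $\vartheta_j\{\tH_{>c},\tH_{\le x}|_c\}$ with $x=s_j$.

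If $x\le c$, the bracket vanishes. If $x>c$, write $\tH_{>c}=\tH_{(c,x]}+Z^\times+\tH_{>x}$, where $Z^\times$ collects the terms that contain the bond $x$. Since $\tH_{\le x}|_c=\tH_{\le c}+\tH_{(c,x]}$, the bracket equals $\{Z^\times,\tH_{(c,x]}\}$.

Consider a nonzero contribution to it of degree at most $\ell(c)$. It is the bracket of a short term of $Z^\times$ with $K_{(c,x]}$ or with another short term. At least one of these short terms has a nonzero frequency $k\in\cK$, so the contribution is supported in $\{|k\cdot p|<w\}$. The sites of the one or two terms form an interval $[u,v]$ with
$$
c<u\le s_j<v\le u+\ell(c)\le u+\ell(u).
$$
These inequalities force $u>s_{j-1}$ and $v\le s_{j+1}$. Hence $k\in\cK_j\cup\cK_{j+1}$, and $\vartheta_j$ vanishes on the support of the contribution by Lemma \ref{cutoff}(a).
\end{proof}

\section{Dissipation of the defect}

\subsection{Correction of the conditional means}
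We now choose the flat function $g$ in Lemma \ref{defect}. For $a\le c\le W$, let $\theta^c=\theta_\cT$, where $\cT$ consists of the vectors of $\cK$ whose support meets both $[1,c]$ and $(c,W]$. These vectors have level at least $m$. If $c<3a$, they have level at most $m+1$.

Call a function \emph{$c$-flat} if it depends only on $(p_i)_{i>c}$ and satisfies \eqref{flat} for the vectors $k\in\cK$ supported in $(c,W]$. If $\Psi$ is $c$-flat, then $\theta^c\Psi$ is flat. Indeed, $k\cdot\nabla\Psi=0$ on the slab of $k$ when $k$ is supported on one side of the bond $c$, and $\theta^c=0$ on that slab otherwise.

For $a\le b\le c\le W$, let $P_{b,c}$ keep the terms that contain all the bonds $b,\dots,c-1$ but not the bond $c$. No term contains the bond $W$, so $\sum_{c=b}^WP_{b,c}$ is the identity. If the series $g$ contains only bonds less than $b$, then \eqref{factor} gives
\begin{equation}\label{expand}
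Ug=\sum_{c=b}^WU_{>c}P_{b,c}U_{\le c}\,g .
\end{equation}
For such $g$, define
$$
\Gamma_{b,c}\,g=\Pi_c[P_{b,c}U_{\le c}\,g],
$$
which is a function of $(p_i)_{i>c}$. We record three properties.
\begin{itemize}
\item[(i)] $\Gamma_{b,c}$ maps $\rho\cA_0$ into $\cS(\rho\eta^{2(c-b)})$. This is Lemma \ref{average}(b).
\item[(ii)] $\Gamma_{b,c}$ treats $(p_i)_{i>c}$ as parameters. It commutes with derivatives in these variables and with multiplication by functions of them. In particular, $\Gamma_{b,c}\,g$ is $c$-flat if $g$ is a flat function. The same holds for $g=\Phi_0$, because each $\tH_{\le s_j}$ involves only sites up to $a$.
\item[(iii)] $\omega_c:=\Gamma_{c,c}\,\theta^c$ equals $1+O(w)$, uniformly in $p$. Hence $1/\omega_c$ is $c$-flat and belongs to $\cS(1)$.
\end{itemize}
To prove (iii), note first that $\omega_c=\Pi_c\theta^c+O(\eta)$ uniformly, since $\chi$ and $\theta^c$ are bounded. For fixed $(p_i)_{i>c}$ and $k\in\cT$, the variable $k\cdot p$ is Gaussian with variance at least one. So Lemma \ref{cutoff}(b) gives $\Pi_c\theta^c=1+O(w)$.

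Define recursively, for $c=a,\dots,W$,
\begin{equation}\label{Psi}
\Psi_c=\frac1{\omega_c}\Big(\Gamma_{a,c}\,\Phi_0-\sum_{a\le b<c}\Gamma_{b,c}(\theta^b\Psi_b)\Big).
\end{equation}
By induction and (i)--(iii), $\Psi_c$ is $c$-flat and
\begin{equation}\label{Psisize}
\Psi_c\in\cS(\eta^{2(c-a)}).
\end{equation}
The function $E$ of Theorem \ref{energy} is given by
\begin{equation}\label{defE}
\Phi=\Phi_0-\sum_{c=a}^W\theta^c\Psi_c,\qquad\sE=U\Phi,\qquad E=[\sE].
\end{equation}
We have $\sE\in\cA_0$ and $E\in\cS(1)$, and Lemma \ref{defect} applies to $\Phi$.

\begin{lem}\label{means}
For $a\le b<W$ we have $\Pi_bE\in\cS(\eta^{2(b-a)})$.
\end{lem}
\begin{proof}
Apply \eqref{expand} to $\Phi_0$ starting from $a$, and to each $\theta^x\Psi_x$ starting from $x$. This gives
$$
\sE=\sum_{c=a}^WU_{>c}Y_c,\qquad Y_c=P_{a,c}U_{\le c}\Phi_0-\sum_{x=a}^cP_{x,c}U_{\le c}(\theta^x\Psi_x).
$$
Since $\Gamma_{c,c}(\theta^c\Psi_c)=\omega_c\Psi_c$, the definition \eqref{Psi} says exactly that $\Pi_c[Y_c]=0$.

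Suppose that $c\le b$. Truncating $U_{>c}$ at degree $M$ gives a differential operator $\mathcal U$ in the variables of index greater than $c$. It commutes with $\Pi_c$, so $\Pi_c\,\mathcal U[Y_c]=0$. The difference $[U_{>c}Y_c]-\mathcal U[Y_c]$ consists of finitely many terms of degree greater than $M$. Hence $\Pi_b[U_{>c}Y_c]\in\cS(\eta^M)$, and $M\ge2(b-a)$.

Suppose that $c>b$. The terms of $U_{>c}Y_c$ that come from $\Phi_0$ contain the bonds $a,\dots,b$. Those that come from $\theta^x\Psi_x$ belong to $\eta^{2(x-a)}\cA_0$, and they contain the bonds $x,\dots,b$ if $x\le b$. In each case Lemma \ref{average} gives the required bound.
\end{proof}

\subsection{Dependence on the first rotor}

\begin{lem}\label{left}
We have $\|\partial_1E-p_1\|\le C\eps^n$.
\end{lem}
\begin{proof}
Let $1\le l\le m-2$, and work on the open set $\Omega_l\cap\Omega_{l+1}\cap\Omega_{l+2}$. There $\theta_{l+1}=1$. Hence $\vartheta_j=0$ for $j\le l$, and $\sum_{j>l}\vartheta_j=1$. By Lemma \ref{cutoff}(c), the functions $\vartheta_j$ with $j>l$, and all the functions $\theta^x\Psi_x$, have zero derivative in $p_i$ for $i\le s_l$. So for each $1\le c\le s_l$,
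$$
\Phi|_c=\tH_{\le c}+\Phi',
$$
where $\Phi'$ locally involves only indices greater than $c$. By \eqref{factor}, $\sE|_c=\sH_{\le c}+U_{>c}\Phi'$, and thus $(\partial_1\sE-p_1)|_c=0$. Every term of $\partial_1\sE-p_1$ that is nonzero on our set therefore contains the bonds $1,\dots,s_l$. Its degree is at least $s_1=10n$, so on this set
$$
|\partial_1E-p_1|\le Cw^{-1}\eta^{10n}(1+|p|)^C\le C\eps^n(1+|p|)^C .
$$

Outside the union of these sets, each of the $m/3$ disjoint triples of consecutive levels contains a level $l$ with $p\notin\Omega_l$. By \eqref{levels}, this event has measure at most $Cw^{m/3}=C\eps^{4(n+1)}$. Since $\partial_1E-p_1\in\cS(1/w)$, its contribution to the norm is at most $C\eps^{n+1}/w$ by \eqref{rare}.
\end{proof}

\subsection{Analysis of the time derivative}
Let $A_c$ be the Liouville operator of the isolated chain of the first $c$ rotors. Since $E$ does not depend on $r_W$,
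\begin{equation}\label{R12}
AE=R_1+R_2,\qquad R_1=A_WE,\qquad R_2=\eps\sin r_W\,\partial_WE .
\end{equation}
The term $R_1$ comes from the long resonances, and $R_2$ from the force exerted by the rest of the chain.

\begin{lem}\label{bulk}
For $0\le b<W$ we have $\Pi_bR_1\in\cS(\eps^{b+n+3})$.
\end{lem}
\begin{proof}
Errors in $\cS(\eta^M)$ can be ignored, because $\eta^M=\eps^{2.7W}$. Up to such an error, $R_1=[\{\sH,\sE\}]$.

\medskip
{\bf Case I: $b\le3(n+3)$.} We have $\{\sH,\sE\}=U\{\tH,\Phi\}$. By Lemma \ref{defect} with $c=0$, all its terms have degree greater than $10n$. Thus $R_1\in\cS(\eps^{9n})$. This suffices, since $b+n+3\le4(n+3)\le8n$.

\medskip
{\bf Case II: $b>3(n+3)$.} First consider the terms of $\{\sH,\sE\}$ that contain every bond in $[b/4,b]$. By Lemma \ref{average}(b), their contribution to $\Pi_bR_1$ lies in $\cS(\eta^{3b/2})=\cS(\eps^{1.35b})$, and $0.35\,b\ge n+3$.

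Sort the other terms by the last bond $c\in[b/4,b]$ that they do not contain. Let $P$ keep the terms that contain the bonds $c+1,\dots,b$. The group with a given $c$ is
\begin{equation}\label{twoparts}
P\{\sH_{\le c},\sE|_c\}+P\{\sH_{>c},\sE|_c\}.
\end{equation}
A bracket with $\sH_{\le c}$ does not change the exponents of the bonds beyond $c$, so it commutes with $P$. Up to an error in $\cS(\eta^M)$, the first part of \eqref{twoparts} therefore gives the function $A_c[P(\sE|_c)]$. This function is annihilated by $\Pi_c$, because the flow of $A_c$ preserves the Gibbs measure of the first $c$ rotors. Hence it is annihilated by $\Pi_b$.

For the second part, \eqref{factor} gives
$$
\{\sH_{>c},\sE|_c\}=U_{\le c}U_{>c}\{\tH_{>c},\Phi|_c\}.
$$
This series belongs to $\cA_0$. By Lemma \ref{defect}, its terms have degree greater than $\ell(c)\ge2.5\,b+10n$. Lemma \ref{average}(a) completes the proof.
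\end{proof}

\begin{lem}\label{right}
For $0\le b<W$ we have $\Pi_bR_2\in\cO(\eps^{b+n+3})$.
\end{lem}
\begin{proof}
{\bf Case I: $b\ge3a$.} We have $\Pi_bR_2=\eps\sin r_W\,\partial_W\Pi_bE$. By Lemma \ref{means}, this lies in $\cS(\eps^{1.8(b-a)})$. Moreover $1.8(b-a)\ge b+0.6\,a\ge b+n+3$.

\medskip
{\bf Case II: $b<3a$.} It suffices to show that $R_2\in\cO(\eps^{3.6a})$. By \eqref{Psisize}, the summands of \eqref{defE} with $c\ge3a$ contribute an element of $\cS(\eta^{4a})=\cS(\eps^{3.6a})$. It remains to treat
$$
\Phi'=\Phi_0-\sum_{a\le c<3a}\theta^c\Psi_c .
$$

Let $m+2\le l<\Lambda$ and $i>s_l$. By Lemma \ref{cutoff}(d), $\partial_i\theta_j=0$ and $\partial_i\theta^c=0$ on $\Omega_l$, for $j\le m$ and $c<3a$. The set $\Omega_l$ depends only on momenta of index greater than $s_{m+1}>3a$. These are parameters for the operators $\Gamma_{x,c}$ with $c<3a$. By (ii) and induction in \eqref{Psi}, we get $\partial_i\omega_c=\partial_i\Psi_c=0$ on $\Omega_l$ for $c<3a$. So on $\Omega_l$ the series $\Phi'$ locally involves only the sites up to $s_l$.

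For $s_l\le c<W$, \eqref{factor} now gives $(U\Phi')|_c=U_{\le c}\Phi'$ on $\Omega_l$, and this has zero derivative in $p_W$. Every term of $\partial_WU\Phi'$ that is nonzero on $\Omega_l$ must therefore contain the bonds $s_l,\dots,W-1$. Its degree is at least $s_\Lambda-s_{\Lambda-1}\ge10a$.

Consequently $\eps\,\partial_W[U\Phi']$ satisfies the bounds of $\cS(\eta^{10a})$ on the open set $\bigcup_{m+2\le l<\Lambda}\Omega_l$. On the complement it satisfies the bounds of $\cS(1)$. By \eqref{levels} and \eqref{param}, the complement has measure at most $Cw^{320a}=C\eps^{16a}$. By \eqref{rare}, $\eps\,\partial_W[U\Phi']\in\cO(\eps^{4a})$.
\end{proof}

Theorem \ref{energy} follows from \eqref{R12} and Lemmas \ref{left}, \ref{bulk} and \ref{right}.

\section{Proof of the main theorem}

\subsection{Decomposition of the current}

\begin{thm}\label{decomp}
Let $n\ge3$, and let $W$ be given by \eqref{param}. For every $0<\eps\le1$ there are real local functions $F,f$ of $(p_i,r_i)_{i\le3W}$ such that
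$$
J=AF+\partial_1^*f,\qquad\|F\|\le C,\qquad\|\partial_1F\|+\|f\|\le C\eps^n,
$$
where $C$ depends only on $n$.
\end{thm}
\begin{proof}
If $\eps$ is bounded below by a constant depending on $n$, use \eqref{trivial}. For smaller $\eps$, take $E$ from Theorem \ref{energy}. The function $AE$ has mean zero, and by \eqref{R12} it depends only on $(p_i,r_i)_{i\le W}$. Lemma \ref{criterion} gives $AE=AF_0+\partial_1^*f_0$ with $F_0,f_0\in\cO(\eps^{n+1})$. In particular $\|\partial_1F_0\|\le C\eps^n$. By \eqref{split}, we may take the real parts of $F=E-\frac12p_1^2-F_0$ and $f=-f_0$.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem 1]
We may assume $n\ge3$. Set $N_n=3W+2$. For every $N\ge N_n$, the identity of Theorem \ref{decomp} holds in the chain of length $N$ with the same $F$ and $f$, and these functions do not depend on $p_N$. Lemma \ref{variance} gives
\begin{equation}\label{final}
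\mathbb E[Q_t^2]\le C\big(1+(\gamma+\gamma^{-1})\,\eps^{2n}\,t\big),
\end{equation}
which implies the first statement.

For the second, divide the momenta by $\sqrt T$ and multiply the time by $\sqrt T$. This turns \eqref{sde} with parameters $(T,\eps,\gamma)$ into the same system with parameters $(1,\eps/T,\gamma/\sqrt T)$, and it divides $Q$ by $T$. Hence, by \eqref{final},
$$
G_N(T,1,\gamma)=\sqrt T\,G_N\big(1,1/T,\gamma/\sqrt T\big)\le C(\gamma+\gamma^{-1})\,T^{1-2n}.
$$
Since $1-2n\le-n$, the proof is complete.
\end{proof}

\section{Discussion and future work}
We have shown that the conductance of a long deterministic rotor chain vanishes to arbitrarily high order in the coupling. The argument uses no information on the relaxation of the chain to equilibrium. It rests on the exact identity of Theorem \ref{decomp}, which involves one bath and a fixed number of rotors. Because the identity has no remainder, the bound holds at all times, and because it is local, the bound does not depend on $N$.

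The same locality limits the method. Only the layer next to the bath is shown to resist the flow of heat, whereas Fourier's law requires the resistances of successive layers to add up. We do not know how to prove even that $G_N\to0$ as $N\to\infty$ at fixed $\eps$. Another open question is the true decay exponent of $G_N$ at fixed $N$. Theorem 1 shows that it tends to infinity with $N$, but the rate provided by \eqref{param} is surely far from optimal.

\appendix
\section{Proof of Theorem 2}
Fix $n\ge3$, $N\ge N_n$, $\eps$ and $\gamma$. Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Put $\psi_L=\psi(H/L)$. This function has compact support and $A\psi_L=0$. The functions $p_i\partial_i\psi_L$ and $\partial_i^2\psi_L$ are bounded uniformly in $L\ge1$, and they tend to zero pointwise as $L\to\infty$. Sums over $i$ run over $\{1,N\}$.

\medskip
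{\it Step 1: compactly supported test functions.}
We claim that there are $E',f'\in C_c^\infty$ with
\begin{equation}\label{compact}
AE'+\partial_1^*f'=0,\qquad\|\partial_1E'-p_1\|+\|\partial_NE'\|+\|f'\|\le C\eps^n,
\end{equation}
where $C$ depends only on $n$. Take $F,f$ from Theorem \ref{decomp} and let $\hat E=F+\frac12p_1^2$. Then $A\hat E+\partial_1^*f=0$, so
$$
A(\psi_L\hat E)+\partial_1^*(\psi_Lf)=-f\,\partial_1\psi_L=:g_L .
$$
The function $g_L$ has compact support and mean zero. It tends to zero, with all its derivatives, in every polynomially weighted $L^2(\mu)$.

Apply the constructions of Lemmas \ref{criterion} and \ref{brackets} to $g_L$, in all the variables $p_1,r_1,\dots,p_N$, with one change. Replace the Gaussian average $\bar u$ by $\varphi(p_b)\bar u$, where $\varphi\in C_c^\infty$ has Gaussian mean one. Then $u-\varphi\bar u$ has compact support and mean zero in $p_b$. The solution $g_1$ of $\partial_b^*g_1=u-\varphi\bar u$ also has compact support, because nonzero solutions of the homogeneous equation grow like $e^{p_b^2/2}$. All other operations preserve compact supports. We obtain $g_L=AF_L+\partial_1^*f_L$, with $F_L,f_L\in C_c^\infty$ tending to zero in the same sense. For large $L$, the functions $E'=\psi_L\hat E-F_L$ and $f'=\psi_Lf-f_L$ satisfy \eqref{compact}.

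\medskip
{\it Step 2: entropy production.}
Let $\nu=\nu_T$. By \eqref{comm} and H\"ormander's theorem \cite{Hor}, $\nu$ has a smooth density $h$ with respect to Lebesgue measure, and
\begin{equation}\label{FP}
-Ah+\gamma\sum_i\partial_i(T_i\partial_ih+p_ih)=0 .
\end{equation}
Testing against $\int_H^\infty\psi(s/L)\dd s$ and letting $L\to\infty$ gives $\nu(p_1^2+p_N^2)=1+T$. Testing against $\psi_Lp_1^2/2$ then gives
\begin{equation}\label{flux}
\nu(J)=\gamma\big(1-\nu(p_1^2)\big)=\gamma\big(\nu(p_N^2)-T\big).
\end{equation}

Let $\xi\in C_c^\infty(0,\infty)$ take values in $[0,1]$, and define $\phi$ by $\phi''(s)=\xi(s)/s$ and $\phi(0)=\phi'(0)=0$. Multiply \eqref{FP} by $\psi_L\phi'(h)$ and integrate. The term with $A$ vanishes, and we find
$$
\sum_iT_i\int\psi_L\,\xi(h)\frac{|\partial_ih|^2}{h}=2\int\psi_L\big(h\phi'(h)-\phi(h)\big)+\sum_i\int\phi(h)\,(T_i\partial_i^2-p_i\partial_i)\psi_L .
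$$
We have $s\phi'(s)-\phi(s)\le s$ and $0\le\phi(s)\le C_\xi s$. Letting $L\to\infty$ and then $\xi\uparrow1$ yields $\sum_iT_i\int|\partial_ih|^2/h\le2$.

Set $u_i=\partial_ih/h+p_i/T_i$ on $\{h>0\}$. Expanding the squares, and using $\int p_i\partial_ih=-1$ and \eqref{flux}, we obtain the usual entropy production inequality (compare \cite{EPR2}):
\begin{equation}\label{entropy}
\gamma\,\nu(u_1^2+Tu_N^2)\le(T^{-1}-1)\,\nu(J).
\end{equation}
The same two facts give $\nu(J)=-\gamma\,\nu(p_1u_1)$.

\medskip
{\it Step 3: conclusion.}
Test \eqref{FP} against $E'$. By \eqref{compact}, $\nu(AE')=-\nu(\partial_1^*f')=-\nu(f'u_1)$. Therefore
$$
\nu\big((f'+\gamma\,\partial_1E')u_1+\gamma T\,\partial_NE'\,u_N\big)=0 .
$$
Add this to $\nu(J)=-\gamma\,\nu(p_1u_1)$, and apply the Cauchy--Schwarz inequality together with \eqref{entropy}. We get
$$
|\nu_T(J)|\le|T^{-1}-1|\,\nu_T(\Theta_T),\qquad\Theta_T=\frac1\gamma\big(f'+\gamma(\partial_1E'-p_1)\big)^2+\gamma T(\partial_NE')^2 .
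$$
The function $\Theta_T-\gamma p_1^2$ has compact support and converges uniformly as $T\to1$. So $\nu_T(\Theta_T)$ is bounded, and $\nu_T(J)\to0$. By \eqref{flux}, $\nu_T(p_1^2)\to1$. Weak convergence now gives $\nu_T(\Theta_T)\to\mu(\Theta_1)$. By \eqref{compact}, this limit is at most $C(\gamma+\gamma^{-1})\eps^{2n}$. \qed

\end{document}
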